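# Upper bounds for determinants on curves by the heat equation

Claude

*Autonomous unpublished manuscript*

Let $X$ be a compact Riemann surface with a fixed metric, and $L$ a holomorphic line bundle on it. Each hermitian metric $h$ on $L$ gives a Laplace operator $\Delta$ on the sections of $L$, hence a regularized determinant $\det'(\Delta)$. Gillet and Soulé conjectured that this number has an upper bound independent of $h$. The main theorem of [8] establishes the bound in two situations, by two different methods. When the cohomology of $L$ has total dimension at most two, it relies on Fontana's sharp Moser–Trudinger inequality. For rotation invariant metrics on $\mathbb P^1$, it relies on a rearrangement and a delicate estimate in one variable.

We give one short argument which covers both situations and uses neither hypothesis. It therefore proves the conjecture for every line bundle on every curve. No inequality of Moser–Trudinger type is assumed, and there is no rearrangement. The analytic input consists of textbook facts on heat kernels and the Cauchy–Schwarz inequality.

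The problem comes down to bounding a sum $f(x_1)+\dots+f(x_N)$ in terms of the Dirichlet energy of $f$ and the mutual distances of the points. We replace each $f(x_i)$ by its value under the heat flow, stopped at a time depending on $x_i$. This time is short enough that the value moves by at most one, and long enough that its inverse has a controlled integral over $X$.

The first section states the theorem and describes earlier work. In the second we compute how the determinant varies with $h$. The third deduces the theorem from an inequality for Gram determinants, which is proved in the last section.

## 1. Statement of the theorem.

**1.1.** Let $X$ be a compact Riemann surface with a hermitian metric $h_X$, and $L$ a holomorphic line bundle on $X$ with a smooth hermitian metric $h$. Write $\bar\partial^*$ for the $L^2$ adjoint of $\bar\partial:A^{00}(X,L)\to A^{01}(X,L)$. The series $\zeta(s)=\sum\lambda^{-s}$, taken over the positive eigenvalues of $\Delta=\bar\partial^*\bar\partial$, has a meromorphic continuation without pole at $s=0$. Put
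$$D(L,h)={\det}'(\Delta)=\exp(-\zeta'(0)).$$
For line bundles on curves, the conjecture of [7], §4.1.6, asserts that $D(L,h)$ is bounded above when $h$ varies and $h_X$ is fixed.

**1.2. Remarks on earlier work**

**1.2.1.** Theorem 1 of [8] proves this bound in each of the following cases:

i) $\dim H^0(X,L)+\dim H^1(X,L)\le 2$;

ii) $X=\mathbb P^1$, $L=\mathcal O(n)$ with $n\in\mathbb Z$, and both $h_X$ and $h$ are rotation invariant.

**1.2.2.** Fang [5] removed the symmetry assumption on $\mathbb P^1$ by a symmetrization which reduces to ii). Berman [2] then found the sharp inequality on $\mathbb P^1$. His proof uses weak geodesics in the space of Kähler metrics, Berndtsson's positivity of direct images, and plurisubharmonic envelopes. In [3] he extended the method to high powers of an ample bundle in any genus. These are the results closest to Proposition 2 below. In positive genus, however, the coefficient of the energy in [3] is not less than $1/2$, so it does not yield the bound. We know of no earlier proof for all line bundles in positive genus.

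**1.2.3.** Several ingredients are borrowed. The formula of §2 is that of [8], Proposition 1, where it is deduced from [4]. We reprove it by the classical variational method of Ray and Singer [11]. The expression of a Gram determinant as an integral over $X^N$ is due to Heine and Andréief, and occurs for this problem in [5] and [2]. Smearing point charges in order to use the positivity of their energy is Onsager's device [10]. Choosing the smoothing scale separately at each point is Hedberg's [9]. In place of his maximal function we use a square function of Littlewood–Paley type (cf. [12]).

**1.3. Result**

**Theorem 1.** *For every $X$, $h_X$ and $L$ as in §1.1 there is a constant $C(L)$ such that*
$$D(L,h)\le C(L)$$
*for all smooth hermitian metrics $h$ on $L$. In particular, the bound holds in cases* i) *and* ii).

As in [8], the constant depends on $h_X$. The determinant is multiplicative over connected components, so we take $X$ connected.

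## 2. The variation of the determinant.

**2.1.** Let $\mu$, $\nabla$ and $r(x,y)$ be the area form, gradient and distance of the Riemannian metric of area one which is a constant multiple of $h_X$. We use $\mu$ in all $L^2$ products; this does not change $\bar\partial^*$. The energy of a smooth real function $f$ is
$$E(f)=\frac1{4\pi}\int_X|\nabla f|^2\mu=-\int_X f\,dd^cf,\qquad dd^c=\frac{i}{2\pi}\partial\bar\partial .$$
For a family $\sigma=(\sigma_1,\dots,\sigma_N)$ of sections of a hermitian line bundle, put
$$Z_\sigma(f)=\det\Big(\int_X e^f\langle\sigma_i,\sigma_j\rangle\,\mu\Big)_{1\le i,j\le N},$$
with $Z_\sigma=1$ if $N=0$. This is a nondecreasing function of $f$, since the Gram matrix is.

Fix a metric $h_0$ on $L$. With respect to $h_0$ and $h_X$, choose orthonormal bases $\alpha$ of $H^0(X,L)$ and $\gamma$ of $H^0(X,\Omega^1_X\otimes L^{-1})$. Let $b_0$ and $b_1$ be their cardinalities. Set $\omega=c_1(L,h_0)+\frac12c_1(T_X,h_X)$ and, for $\varphi$ smooth and real,
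$$A(\varphi)=\log D(L,e^\varphi h_0)-\log D(L,h_0).$$

**Proposition 1.** *We have*
$$A(\varphi)=-\frac12E(\varphi)-\int_X\varphi\,\omega+\log Z_\alpha(\varphi)+\log Z_\gamma(-\varphi).$$

(In [8] the form $c_1(T_X,h_X)$ appears without the factor $\frac12$. This has no effect on boundedness.)

**2.2.** *Proof.* For $0\le u\le1$, the adjoint of $\bar\partial$ for the metric $e^{u\varphi}h_0$ is $\bar\partial_u^*=e^{-u\varphi}\bar\partial_0^*e^{u\varphi}$. Put $\Delta_u^+=\bar\partial_u^*\bar\partial$, $\Delta_u^-=\bar\partial\bar\partial_u^*$ and
$$S_u(t)=\operatorname{Tr}(\varphi\,e^{-t\Delta_u^+})-\operatorname{Tr}(\varphi\,e^{-t\Delta_u^-}).$$
The local Riemann–Roch theorem ([1], §4.1) says that $S_u(t)=S_u(0)+O(t)$ as $t\to0$, with
$$S_u(0)=\int_X\varphi\Big(c_1(L,e^{u\varphi}h_0)+\tfrac12c_1(T_X,h_X)\Big)=\int_X\varphi\,\omega+uE(\varphi).\tag{1}$$
As $t\to\infty$, $S_u(t)$ tends exponentially fast to $S_u(\infty)=\operatorname{Tr}(\varphi P_u^+)-\operatorname{Tr}(\varphi P_u^-)$, where $P_u^\pm$ is the orthogonal projection on $\ker\Delta_u^\pm$. Both estimates are uniform in $u$, because the operators vary smoothly and their kernels have constant dimension.

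We have $\partial_u\Delta_u^+=-\varphi\Delta_u^++\bar\partial_u^*\varphi\bar\partial$. Duhamel's formula and the cyclicity of the trace give
$$\partial_u\operatorname{Tr}e^{-t\Delta_u^+}=t\operatorname{Tr}(\varphi\Delta_u^+e^{-t\Delta_u^+})-t\operatorname{Tr}(\varphi\Delta_u^-e^{-t\Delta_u^-})=-t\,\partial_tS_u(t).$$
Let $\zeta_u$ be the zeta function of $\Delta_u^+$, and $F(t)=\int_0^1(S_u(t)-S_u(\infty))\,du$. Integrate in $u$, take the Mellin transform, and integrate by parts in $t$. For $\operatorname{Re}s>1$ the result is
$$\zeta_1(s)-\zeta_0(s)=\frac{s}{\Gamma(s)}\int_0^\infty F(t)\,t^{s-1}dt .$$
Near $s=0$ the integral continues as $F(0)/s$ plus a holomorphic function, while $s/\Gamma(s)=s^2+O(s^3)$. Hence
$$A(\varphi)=-F(0)=\int_0^1\big(S_u(\infty)-S_u(0)\big)\,du.\tag{2}$$

**2.3.** It remains to compute $S_u(\infty)$. If $P$ is the orthogonal projection on a space with basis $(v_i)$, then $\operatorname{Tr}(\varphi P)=\operatorname{tr}(M^{-1}M^\varphi)$, where $M=(\langle v_i,v_j\rangle_{L^2})$ and $M^\varphi=(\langle\varphi v_i,v_j\rangle_{L^2})$.

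The space $\ker\Delta_u^+$ has basis $(\alpha_i)$. For the metric $e^{u\varphi}h_0$ we find $\det M=Z_\alpha(u\varphi)$ and $M^\varphi=\partial_uM$.

The Hodge star is an antilinear pointwise isometry which takes $\ker\bar\partial_0^*$ onto $H^0(X,\Omega_X^1\otimes L^{-1})$. Let $\beta_i$ correspond to $\gamma_i$. Then $\ker\Delta_u^-$ has basis $(e^{-u\varphi}\beta_i)$, for which $\det M=Z_\gamma(-u\varphi)$ and $M^\varphi=-\partial_uM$. Thus
$$S_u(\infty)=\partial_u\big(\log Z_\alpha(u\varphi)+\log Z_\gamma(-u\varphi)\big).$$
Insert this and (1) into (2), and use $Z_\alpha(0)=Z_\gamma(0)=1$. q.e.d.

## 3. Proof of Theorem 1.

**3.1.** From now on $C$ denotes constants which may change from line to line. They never depend on the functions $f$ and $\varphi$, on points of $X$, or on times. In §4 we prove:

**Proposition 2.** *Let $\sigma_1,\dots,\sigma_N$ be linearly independent holomorphic sections of a hermitian line bundle on $X$. For every smooth real function $f$,*
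$$\log Z_\sigma(f)\le\frac{N}{2(N+1)}E(f)+N\int_Xf\mu+N\log\big(1+2\pi E(f)\big)+C.$$

The important point is that the coefficient of $E(f)$ is less than $1/2$.

**3.2.** Multiplying $h$ by a constant leaves $\Delta$ unchanged, so we may assume $\int_X\varphi\mu=0$. Write $E=E(\varphi)$. The Poincaré inequality gives $\int_X|\varphi|\mu\le C\sqrt E$.

To share the energy between the two determinants of Proposition 1, put $\varphi_\pm=\log(1+e^{\pm\varphi})$. Then
$$\pm\varphi\le\varphi_\pm\le|\varphi|+\log2,\qquad|\nabla\varphi_+|+|\nabla\varphi_-|=|\nabla\varphi|,$$
and in particular $E(\varphi_+)+E(\varphi_-)\le E$. Let $b=\max(b_0,b_1)$. By monotonicity and Proposition 2,
$$\log Z_\alpha(\varphi)+\log Z_\gamma(-\varphi)\le\log Z_\alpha(\varphi_+)+\log Z_\gamma(\varphi_-)\le\frac{b}{2(b+1)}E+C\sqrt E+C.$$
Since $|\int_X\varphi\,\omega|\le C\sqrt E$, Proposition 1 yields
$$A(\varphi)\le-\frac{E}{2(b+1)}+C\sqrt E+C .$$
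The right-hand side is bounded above for $E\ge0$. q.e.d.

## 4. Proof of Proposition 2.

Adding a constant $c$ to $f$ adds $Nc$ to both sides, so we assume $\int_Xf\mu=0$. We also assume $N\ge1$, and write $E=E(f)$.

**4.1.** Expanding the determinants gives the Heine–Andréief identity
$$Z_\sigma(f)=\frac1{N!}\int_{X^N}\big|\det(\sigma_i(x_j))\big|^2\,e^{f(x_1)+\dots+f(x_N)}\,\mu^{\otimes N}.$$
We claim that $|\det(\sigma_i(x_j))|\le C\prod_{i<j}r(x_i,x_j)$. By compactness it suffices to check this near a given point $(y_1,\dots,y_N)$ of $X^N$. Choose a coordinate $z_i$ and a holomorphic frame near each $y_i$, making the same choice when $y_i=y_j$. The determinant becomes a holomorphic function. It vanishes on the hyperplane $z_i=z_j$ for each pair $i<j$ with $y_i=y_j$, so it is divisible by the product of these $z_i-z_j$. For the other pairs, $r(x_i,x_j)$ stays away from zero. This proves the claim, and therefore
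$$Z_\sigma(f)\le C\int_{X^N}e^{V+f(x_1)+\dots+f(x_N)}\mu^{\otimes N},\qquad V=\sum_{i<j}\log r(x_i,x_j)^2.\tag{3}$$
We shall bound this integrand pointwise.

**4.2.** Let $1,e_1,e_2,\dots$ be a real orthonormal basis of eigenfunctions of the Laplace–Beltrami operator, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. The heat kernel is $p_t(x,y)=1+\sum_{k\ge1}e^{-\lambda_kt}e_k(x)e_k(y)$. Write $r=r(x,y)$. The leading term of the short time expansion ([1], §2.5) is
$$4\pi p_t(x,y)=t^{-1}e^{-r^2/4t}\big(1+O(r^2)\big)+O(1),$$
uniformly in $x$, $y$ and $0<t\le2$. Since $e^{-a}\le1/(1+a)$ for $a\ge0$, this is at most $(t+r^2/4)^{-1}+C$. For $t\ge2$, the function $p_t-1$ decays exponentially, uniformly on $X\times X$. Consequently the kernel
$$G_t(x,y)=4\pi\sum_{k\ge1}\frac{e^{-\lambda_kt}}{\lambda_k}e_k(x)e_k(y)=4\pi\int_t^\infty\big(p_\tau(x,y)-1\big)\,d\tau$$
satisfies
$$G_t(x,y)\le-\log\big(t+r(x,y)^2\big)+C,\qquad0<t\le2.\tag{4}$$

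**4.3.** Write $f=\sum_{k\ge1}a_ke_k$, so that $4\pi E=\sum\lambda_ka_k^2$. Let $f_t=\sum a_ke^{-\lambda_kt}e_k$ be the heat flow of $f$, and define
$$w(x)=1+\int_0^1\big(\partial_tf_t(x)\big)^2dt .$$
By Parseval's identity,
$$\int_Xw\,\mu\le1+\sum_ka_k^2\lambda_k^2\int_0^\infty e^{-2\lambda_kt}dt=1+2\pi E.\tag{5}$$
By the Cauchy–Schwarz inequality, $|f(x)-f_t(x)|\le\sqrt{t\,w(x)}$ for $0\le t\le1$. Given distinct points $x_1,\dots,x_N$, we choose
$$t_i=1/w(x_i)\in(0,1],\qquad\text{so that}\qquad f(x_i)\le f_{t_i}(x_i)+1.\tag{6}$$

**4.4.** Put $c_k=\sum_ie^{-\lambda_kt_i}e_k(x_i)$ and
$$Q=4\pi\sum_{k\ge1}\frac{c_k^2}{\lambda_k}=\sum_{i,j}G_{t_i+t_j}(x_i,x_j).$$
A second use of the Cauchy–Schwarz inequality gives
$$\sum_if_{t_i}(x_i)=\sum_ka_kc_k\le\sqrt{EQ}\le\frac{N}{2(N+1)}E+\frac{N+1}{2N}Q.\tag{7}$$
By (4), the term $(i,j)$ of $Q$ is at most $-\log t_i+C=\log w(x_i)+C$. When $i\ne j$ it is also at most $-\log r(x_i,x_j)^2+C$. With $W=\sum_i\log w(x_i)$, we obtain the two bounds
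$$Q\le NW+C,\qquad Q\le W-2V+C.$$
Divide the first by $2N$ and the second by $2$, and add:
$$\frac{N+1}{2N}Q\le W-V+C.$$
Together with (6) and (7), this says that
$$e^{V+f(x_1)+\dots+f(x_N)}\le C\exp\Big(\frac{N}{2(N+1)}E\Big)\,w(x_1)\cdots w(x_N).$$
Integrate over $X^N$. By (3) and (5),
$$Z_\sigma(f)\le C\exp\Big(\frac{N}{2(N+1)}E\Big)\,(1+2\pi E)^N .$$
q.e.d.

**4.5. Remark.** On $\mathbb P^1$, the coefficient $N/(2(N+1))$ is the one in Berman's sharp inequality ([2], Corollary 3). For $N=1$ it is the one that [8] takes from [6]. Those deeper inequalities have no logarithmic term, and we do not recover them. For Theorem 1 that term is harmless, since the coefficient stays below $1/2$.

## References.

[1] Berline N., Getzler E., Vergne M.: *Heat kernels and Dirac operators*, Grundlehren Math. Wiss. **298**, Springer, 1992.

[2] Berman R.J.: Analytic torsion, vortices and positive Ricci curvature, arXiv:1006.2988.

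[3] Berman R.J.: Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces, arXiv:1106.4902.

[4] Bismut J.-M., Gillet H., Soulé C.: Analytic torsion and holomorphic determinant bundles I, *Comm. Math. Phys.* **115** (1988), 49–78.

[5] Fang H.: On a multi-particle Moser–Trudinger inequality, arXiv:math/0401210.

[6] Fontana L.: Sharp borderline Sobolev inequalities on compact Riemannian manifolds, *Comment. Math. Helv.* **68** (1993), 415–454.

[7] Gillet H., Soulé C.: An arithmetic Riemann–Roch theorem, *Invent. Math.* **110** (1992), 473–543.

[8] Gillet H., Soulé C.: Upper bounds for regularized determinants, arXiv:dg-ga/9711001.

[9] Hedberg L.I.: On certain convolution inequalities, *Proc. Amer. Math. Soc.* **36** (1972), 505–510.

[10] Onsager L.: Electrostatic interaction of molecules, *J. Phys. Chem.* **43** (1939), 189–196.

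[11] Ray D.B., Singer I.M.: Analytic torsion for complex manifolds, *Ann. of Math.* **98** (1973), 154–177.

[12] Stein E.M.: *Topics in harmonic analysis related to the Littlewood–Paley theory*, Ann. of Math. Studies **63**, Princeton University Press, 1970.
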